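\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lmm}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{crl}{Corollary}
\def\proof{\noindent{\bf Proof. }}
\def\cq{\hfill$\square$\medskip}
\def\d{{\rm d}}
\def\eps{\varepsilon}
\newcommand{\ii}{{\rm i}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{{\cal K}}
\newcommand{\bq}{{\bf q}}
\newcommand{\bV}{{\bf V}}
\newcommand{\sE}{{\sf E}}
\newcommand{\tr}{{\rm tr}\,}

\title{Counting bipartite maps in growing genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an explicit asymptotic equivalent for the number of bipartite
maps whose genus tends to infinity. The face degrees range over an
arbitrary finite set and carry arbitrary weights. The formula is
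uniform, from slowly growing genus up to genus proportional to the
size, for any proportion below the maximal one. As applications, we
obtain the large-order behavior of the genus expansion of the
associated matrix models, in the form predicted by eigenvalue
tunnelling, and we show that the classical fixed-genus formula for
quadrangulations with $n$ faces holds precisely when $g=o(n^{1/3})$.
The proof is a sharp large deviation analysis of labeled trees.
\end{abstract}

\noindent{\bf Keywords.} Maps, high genus, asymptotic enumeration,
labeled trees, Painlev\'e I.

\medskip

\noindent{\bf MSC.} 05A16 ; 05C30 ; 60C05 ; 60F10

\section{Introduction}

\subsection{Motivation}

Let $Q_g^n$ be the number of rooted bipartite quadrangulations of
genus $g$ with $n$ faces, which is also the number of rooted maps of
genus $g$ with $n$ edges. Bender \& Canfield \cite{BC} proved that for
fixed $g$,
\begin{equation}\label{BCf}
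Q_g^n\sim t_g\,n^{5(g-1)/2}\,12^n\qquad\mbox{as }n\to\infty .
\end{equation}
Miermont \cite{Mi} recovered this from scaling limits of labeled maps,
as part of his study of random surfaces of arbitrary fixed genus. The
same pattern holds for other face degrees, by Gao \cite{Gao} and
Chapuy \cite{Ch09}.

The genus can however be as large as $n/2$, and much less is known
when it grows. Budzinski \& Louf \cite{BL1,BL2} counted triangulations
and bipartite maps of genus proportional to their size, up to a factor
$e^{o(n)}$. Their estimates underlie the current work on random maps
of high genus, see for instance \cite{Li}. True equivalents were
obtained by Elvey Price, Fang, Louf \& Wallner \cite{EFLW} for maps
with one face, which satisfy a linear recurrence. The parallel problem
for Weil--Petersson volumes is the subject of \cite{WP}.

A closely related question comes from two-dimensional quantum gravity,
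where one sums over all sizes and asks how the result grows with $g$.
Shenker \cite{Sh} and David \cite{Da} predicted a growth of order
$(2g)!$, governed by the tunnelling of one eigenvalue in a matrix
model. Mari\~no, Schiappa \& Weiss \cite{MSW} made the prediction
precise for one-cut models. Factorial upper bounds are proved in great
generality by Borot, Eynard \& Giacchetto \cite{BEG}.

In this paper we answer both questions, up to a factor $1+o(1)$, for
bipartite maps with bounded face degrees. We use no recurrence special
to small degrees, such as that of Carrell \& Chapuy \cite{CC} for
quadrangulations.

Here is the idea. If each vertex receives a weight $N$, the sum over
maps of all genera and a given size is a sum over labeled plane trees,
in which a leaf with label $\ell$ contributes $N+\lceil\ell/2\rceil$
(Section \ref{s:trees}). Trees of size $O(N^{4/5})$ correspond to
bounded genus, and are described by the Painlev\'e I equation (Section
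\ref{s:small}). A much larger tree gains weight by growing one long
branch towards high labels, with small bushes attached to it. Along
this branch the problem is almost linear. We trap its solution between
explicit sub- and supersolutions, which carry the Painlev\'e
asymptotics to trees of size proportional to $N$ (Section
\ref{s:large}). The genus is then extracted by a local limit theorem
(Sections \ref{s:complex} and \ref{s:proofs}).

\subsection{Maps and weights}

A map is a connected graph cellularly embedded in a closed orientable
surface, up to orientation-preserving homeomorphism. It is rooted if
an oriented edge is distinguished. Fix an integer $J\geq1$ and
nonnegative weights $\bq=(q_2,\ldots,q_{J+1})$ with $q_{J+1}>0$. The
weight of a bipartite map is the product of $q_{\deg(f)/2}$ over its
faces $f$, all other $q_k$ being zero. We let $B_{g,V}$ be the total
weight of rooted bipartite maps of genus $g$ with $V$ vertices. By
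Euler's formula,
$$V+2g=2+\sum_f\big(\deg(f)/2-1\big),$$
so $B_{g,V}$ is finite, and it vanishes unless $V+2g\equiv2$ modulo
$d=\gcd\{k-1:q_k>0\}$.

Our results are expressed with the two functions
\begin{equation}\label{defH}
\varphi(r)=\sum_kq_k\binom{2k-1}{k}r^k,\qquad
H(r,\kappa)=\sum_kq_kr^{k-1}\sum_{s=0}^{k-1}\binom{2s}{s}
\Big(2\cosh\frac\kappa2\Big)^{2(k-1-s)} .
\end{equation}
We will see that $H(r,0)=\varphi'(r)$. Let $r_c>0$ solve
$\varphi'(r_c)=1$, and set $x_c=r_c-\varphi(r_c)$. For $0<x<x_c$,
define $r=r(x)\in(0,r_c)$ and $\kappa=\kappa(x)>0$ by
$$r=x+\varphi(r),\qquad H(r,\kappa)=1 .$$
The function $\kappa$ decreases to $0$ at $x_c$, and is $O(\log 1/x)$
at $0$. Writing partial derivatives of $H$ as subscripts, we set
$$A(x)=2\int_x^{x_c}\kappa(y)\,\d y,\qquad
P(x)=\frac{2\cosh(\kappa/2)\,r^{3/2}}{\sqrt{H_\kappa(r,\kappa)}},\qquad
\varpi(x)=-\Big(x\frac{\d}{\d x}\Big)^2\log A(x).$$
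Finally, if $A_\lambda$ is the function $A$ for the weights
$\lambda\bq$, let
$$\sE(x)=1+\frac{2x\kappa(x)}{A(x)}
-\frac{\partial}{\partial\lambda}\log A_\lambda(x)\Big|_{\lambda=1}.$$

\subsection{Main results}

\begin{thm}\label{main}
The function $\varpi$ is positive. For $g,V\geq1$ there is a unique
$x\in(0,x_c)$ such that $2x\kappa(x)/A(x)=V/2g$. With this value of
$x$, for every $\eps>0$,
$$B_{g,V}\sim\frac{d\,P(x)}{\sE(x)\sqrt{2\pi^3\varpi(x)}}\;
(2g)^{2g-5/2}\,e^{-2g}\,A(x)^{1/2-2g}\,x^{-V}$$
as $g\to\infty$, uniformly over $V\geq\eps g$ such that
$V+2g\equiv2\pmod d$.
\end{thm}

The proof shows that $2g\,\sE(x)$ is the typical number of edges. If
$q_p=1$ is the only nonzero weight, the theorem counts bipartite
$2p$-angulations. For quadrangulations it reads as follows.

\begin{crl}\label{quad}
Let $V=n+2-2g$, and let $\kappa>0$ solve
$$\frac{\kappa\,(1+2\cosh\kappa)}{(2+\cosh\kappa)\sinh\kappa}=\frac{V}{n+2}.$$
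Set $r=(4+2\cosh\kappa)^{-1}$, $x=r-3r^2$ and $A=r\sinh\kappa-2x\kappa$.
As $g\to\infty$, uniformly for $g\leq(1/2-\eps)n$,
$$Q_g^n\sim\frac{r\sqrt{\coth(\kappa/2)}}{(2n+1)\sqrt{2\pi^3\varpi(x)}}\;
(2g)^{2g-3/2}\,e^{-2g}\,A^{1/2-2g}\,x^{-V}.$$
Moreover, for every sequence $g=o(\sqrt n)$,
\begin{equation}\label{third}
Q_g^n\sim t_g\,n^{5(g-1)/2}\,12^n
\exp\Big(-\frac{5\sqrt{10}}{28}\,\frac{g^{3/2}}{\sqrt n}\Big).
\end{equation}
\end{crl}

Our second theorem gives the large-order behavior of the genus
expansion.

\begin{thm}\label{order}
For every $x\in(0,x_c)$, as $g\to\infty$,
$$\sum_VB_{g,V}\,x^V\sim\frac{P(x)}{\sE(x)\sqrt{2\pi^3}}\;
\Gamma\Big(2g-\frac32\Big)\,A(x)^{1/2-2g}.$$
\end{thm}

\noindent{\bf Comments.}

\noindent{\bf 1.} Bounded genera are covered by \cite{BC,Gao,Ch09}.
The range left open is $V=o(g)$, where the genus is almost maximal. We
also do not treat odd or unbounded degrees, and when several degrees
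are allowed we do not prescribe the number of faces of each degree. In
these last two respects the cruder estimate of \cite{BL2} is more
general.

\medskip

\noindent{\bf 2.} The formula is accurate early. For $n=10$ and $g=3$,
Corollary \ref{quad} gives about $5.1\cdot10^9$, while
$Q_3^{10}=4721384790$.

\medskip

\noindent{\bf 3.} Several ingredients are borrowed. The tree formula
is a form of the string equation for orthogonal polynomials
\cite{BIZ}, which Fusy \& Guitter \cite{FG} interpreted with
blossoming trees. Moments of the sum of the labels in a random tree
were computed by Chassaing \& Janson \cite{CJ}, and related to the
constants $t_g$ by Chapuy \cite{Ch10}. Propagating a guessed
equivalent through a positive recurrence is the principle of
\cite{EFLW}. The guess itself is the one-instanton term of
\cite{Da,MSW}. The work here lies in controlling the nonlinear
recurrence for general weights, uniformly down to the critical window,
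and in extracting the genus.

\section{Labeled trees}\label{s:trees}

\subsection{Paths}

A {\em $k$-path} is a walk from $0$ to $-1$ with $2k-1$ steps $\pm1$.
It has $k$ down-steps, and the {\em offset} of a down-step is the
height at which it starts. Let $n_{k,j}$ be the number of $k$-paths
with a marked down-step of offset $j$, and set
$K_j(r)=\sum_kq_kn_{k,j}r^{k-1}$. Note that $K_j=0$ for $|j|>J$, and
that $K_{\pm1}>0$.

\begin{lmm}\label{paths}
{\rm (i)} The multiset of offsets of a uniform $k$-path has a
symmetric law.

\noindent{\rm (ii)} Among $k$-paths with a marked down-step of offset
$j$, the sum of the other $k-1$ offsets has mean $(k-2)j/2$.

\noindent{\rm (iii)} We have $\sum_jK_j(r)e^{j\kappa}=H(r,\kappa)$,
$H(r,0)=\varphi'(r)$ and $H_{\kappa\kappa}(r,0)=r\varphi''(r)/3$.
\end{lmm}

\proof Close the path into a cyclic walk by adding a marked up-step
from $-1$ to $0$. Call level $j$ the segment $[j-1,j]$. Each level is
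crossed as often upwards as downwards. Reflecting heights by
$h\mapsto-1-h$ and reversing time preserves the marked up-step and
negates the levels, which gives (i). If a down-step at level $j$ is
also marked, the reflection $h\mapsto j-1-h$ exchanges the roles of
the two marks and sends level $i$ to level $j-i$. So the sum of all
$k$ offsets has mean $kj/2$, which gives (ii).

For (iii), cut the path at the marked step. With $u=\zeta/(1+\zeta^2)$,
this gives $\sum_kn_{k,j}u^{2k-2}=\zeta^{2|j|}/(1-4u^2)$, whence
$$\sum_{k,j}n_{k,j}e^{j\kappa}u^{2k-2}
=\frac1{\sqrt{1-4u^2}\,\big(1-4u^2\cosh^2(\kappa/2)\big)} .$$
This is the first identity. The second holds because
$\sum_jn_{k,j}=k\binom{2k-1}k$. At $\kappa=0$, the second
$\kappa$-derivative of the last display is $2u^2(1-4u^2)^{-5/2}$,
while multiplying its $k$-th term by $k-1$ yields
$6u^2(1-4u^2)^{-5/2}$. This is the third identity. \cq

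\subsection{The tree formula}

A {\em labeled tree} is a plane tree with integer labels, in which
every internal node has $k\geq2$ children and carries a $k$-path. The
label of the $i$-th child is that of its parent plus the offset of the
$i$-th down-step. The weight of the tree is the product of the $q_k$
over internal nodes, and its {\em size} is its number of leaves. Trees
of nonzero weight have size $1$ modulo $d$. The total weight of trees
of size $m$ with a given root label is $b_m=[x^m]r(x)$. By classical
singularity analysis \cite{FS}, $b_m\asymp x_c^{-m}m^{-3/2}$ for large
$m\equiv1\pmod d$.

Let $T_m(\ell)$ be the total weight of trees of size $m$ with root
label $\ell$, when each leaf $v$ is given the additional factor
$N+\lceil\ell_v/2\rceil$, where $\ell_v$ is its label. This is a
polynomial in $N$, and so is
$$U_m(N)=\sum_{m'+m''=m}T_{m'}(0)\,T_{m''}(-1).$$
Let $\widetilde B_{g,V}$ be defined as $B_{g,V}$, except that a map
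with $E$ edges is counted $E+1$ times.

\begin{prp}\label{formula}
For $m\geq3$, we have $U_m(N)=\sum_g\widetilde B_{g,m-2g}\,N^{m-2g}$.
\end{prp}

\proof It suffices to treat large integers $N$. Let $W=XX^*$, where
$X$ is an $N\times N$ matrix of independent standard complex Gaussian
variables. Tilt its law by $\exp(\sum_kp_k\tr W^k/k)$, with
$p_2,\ldots,p_{J+1}\leq0$. We compute the Taylor series at $p=0$ of
${\rm Var}(\tr W)$ in two ways.

By Wick's formula \cite[Chapter 3]{LZ}, it counts properly bicolored
maps with two distinguished faces of degree $2$, with weight $N$ per
vertex and $p_k$ per other face of degree $2k$. Collapse these two
faces. Apart from a term $N^2$, we obtain bicolored maps with $E$
edges, in which they can be reinserted in $E(E+1)$ ways. Since a
bicolored map with a marked edge is the same as a rooted bipartite
map, each rooted map is counted $E+1$ times.

On the other hand, let $\Pi_i$ be the monic orthogonal polynomials for
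the even weight
$w(y)=|y|\exp(-y^2+\sum_kp_ky^{2k}/k)$ on $\mathbb{R}$. Let $h_i$ be
their squared norms and $R_i=h_i/h_{i-1}$, so that
$y\Pi_i=\Pi_{i+1}+R_i\Pi_{i-1}$. The eigenvalues of $W$ form the
orthogonal polynomial ensemble attached to
$\Pi_0,\Pi_2,\ldots,\Pi_{2N-2}$ in the variable $y^2$. Hence
${\rm Var}(\tr W)=h_{2N}/h_{2N-2}=R_{2N}R_{2N-1}$. Now expand
$\int(\Pi_i\Pi_{i-1}w)'=0$. The integral $\int\Pi_i\Pi_{i-1}w/y$ equals
$h_{i-1}$ for odd $i$ and $0$ for even $i$, so we get
$$R_i=\lceil i/2\rceil+\sum_kp_k\sum_{k\mbox{\scriptsize-paths}}\
\prod_{\mbox{\scriptsize offsets }j}R_{i+j}.$$
Iterating this equation expands $R_{2N+\ell}$ over labeled trees with
root label $\ell$. Put $p_k=q_kt^{k-1}$ and extract the coefficient of
$t^{m-2}$. \cq

\subsection{The critical point}

The equation $H(r,\kappa)=1$ defines $r$ as an even analytic function
of $\kappa\in\mathbb{R}$. So $x$, $A$ and $H_\kappa$ are analytic in
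$\kappa$ as well. Throughout the paper we write
$$\delta=1-x/x_c,\qquad \Phi=\varphi''(r_c)/2,\qquad
\varsigma=H_{\kappa\kappa}(r_c,0)=2r_c\Phi/3 .$$
Expanding the equations that define $r$ and $\kappa$ gives, as
$x\to x_c$,
\begin{equation}\label{crit}
r_c-r\sim\sqrt{\frac{x_c\delta}\Phi},\qquad
\kappa^2\sim\frac{4\sqrt{\Phi x_c\delta}}{\varsigma},\qquad
\frac Ax\sim a\,\delta^{5/4},\qquad
a=\frac{16\,(\Phi x_c)^{1/4}}{5\sqrt\varsigma}.
\end{equation}
For $x$ bounded away from $0$, we thus have
$\kappa\asymp H_\kappa\asymp\delta^{1/4}$, $A\asymp\delta^{5/4}$ and
$|\d x/\d\kappa|\asymp\kappa^3$. It follows that if $f$ is $\kappa^p$
times an analytic function of $\kappa$, then
\begin{equation}\label{deriv}
\d^nf/\d x^n=O(\kappa^p\delta^{-n}).
\end{equation}

\section{Small trees}\label{s:small}

From now on $\Theta>0$ is fixed, $N$ is a large real number, and we
consider sizes $m\leq\Theta N$. We set
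$$M=N^{4/5},\qquad G=(m/M)^5,\qquad z=z(\ell)=N+\ell/2+1/4 .$$
The quantity $G$ will turn out to be comparable to the genus. A leaf
with label $\ell$ has factor $z-(-1)^\ell/4$. In this section and the
next, all root labels satisfy $N/5\leq z\leq(3+J\Theta)N$. Constants
$c,C>0$, and implicit ones, depend only on $\bq$ and $\Theta$ unless
otherwise stated.

\subsection{Bushes}

Choose a labeled tree of size $m$ with root label $\ell$, with
probability proportional to its weight. Let ${\cal H}$ be its height,
and let $Y=\sum_v(\ell_v-\ell)/2$, the sum being over the leaves.
Given its degree sequence, the underlying plane tree is uniform. Its
degrees are bounded and no node has exactly one child, so the main
theorem of Addario-Berry \cite{AB} gives
\begin{equation}\label{height}
\PP({\cal H}\geq h)\leq Ce^{-ch^2/m}.
\end{equation}
The law of the labels of the leaves is unchanged if the offsets at
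each node are assigned to its children in uniform random order. Given
the plane tree, $Y$ is then a sum of independent variables, one for
each internal node. They are centered by Lemma \ref{paths}(i), and
each is bounded by $J$ times the size of the subtree at that node. The
squares of these sizes add up to at most $m^2{\cal H}$. By Hoeffding's
lemma and (\ref{height}),
\begin{equation}\label{expmom}
\sup_m\E\exp\big(\lambda|Y|/m^{5/4}\big)<\infty\qquad\mbox{for every }\lambda>0 .
\end{equation}

For $m=O(M)$ we write $T_m(\ell)=b_mz^m\,\E\prod_v(1+\zeta_v)$, where
$\zeta_v=((\ell_v-\ell)/2-(-1)^{\ell_v}/4)/z$. These numbers are
uniformly $o(1)$, and
\begin{equation}\label{zeta}
\sum_v\zeta_v=\frac Yz+O\Big(\frac mN\Big),\qquad
\sum_v\zeta_v^2=O\Big(\frac{m({\cal H}+1)^2}{N^2}\Big).
\end{equation}

\begin{lmm}\label{bush}
Let $S_\ell(t)=\sum_{m\leq M}T_m(\ell)t^m$. If $t\asymp1/N$ and $x=tz$
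satisfies $\delta\geq1/(3M)$, then
$$S_\ell(t)=r(x)+(-1)^\ell t\rho(x)+O(N^{-2}\delta^{-2}),$$
where $\rho$ is an analytic function of $r\in[0,r_c]$. Moreover,
$T_m(\ell)\leq Cb_mz^m$ for $m\leq M$.
\end{lmm}

\proof The difference $\prod(1+\zeta_v)-1-\sum\zeta_v$ is
$O\big(((\sum\zeta_v)^2+\sum\zeta_v^2)e^{|\sum\zeta_v|}\big)$. By
(\ref{height}), (\ref{expmom}) and (\ref{zeta}), its absolute value
has expectation $O(m^{5/2}/N^2)$. Since $\E Y=0$,
$$T_m(\ell)=b_mz^m-\tfrac14(-1)^\ell b'_mz^{m-1}+O(b_mz^mm^{5/2}/N^2),$$
where $b'_m=b_m\E\sum_v(-1)^{\ell_v-\ell}$. This gives the last claim.
Decomposing at the root shows that
$\sum b'_mx^m=x/(1-H(r,\ii\pi))$. The denominator is positive on
$[0,r_c]$, because $H(r,\ii\pi)=\sum(-1)^jK_j<\varphi'(r)$. We take
$\rho=-1/(4(1-H(r,\ii\pi)))$. The error terms add up to
$O(N^{-2}\sum_mme^{-\delta m})=O(N^{-2}\delta^{-2})$. Since
$|b'_m|\leq mb_m$, the terms $m>M$ of the two main series contribute
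$O(M^{-1/2}(\delta M)^{-2})$, which is the same bound as
$N^2=M^{5/2}$. \cq

\subsection{The Painlev\'e window}

Let $u(s)=\sum_{g\geq0}u_gs^{(1-5g)/2}$, with $u_0=1$, be the formal
solution of $u^2-u''/6=s$. We use the following result of Kapaev
\cite{Ka}, in the form given in \cite{GLM}: with $A_0=8\sqrt3/5$,
\begin{equation}\label{stokes}
u_g\sim-\frac{3^{1/4}}{2\pi^{3/2}}\,\Gamma\Big(2g-\frac12\Big)A_0^{1/2-2g}
\qquad\mbox{as }g\to\infty .
\end{equation}

\begin{lmm}\label{window}
Fix $X>1$. As $N\to\infty$, uniformly for $M\leq m\leq XM$ with
$m\equiv1\pmod d$,
$$T_m(\ell)\sim d\sqrt{\frac{x_c}\Phi}\,m^{-3/2}\Big(\frac z{x_c}\Big)^m
{\cal F}\Big(\frac{m^{5/4}}{az}\Big),\qquad
{\cal F}(y)=\sum_{g\geq0}\frac{-u_g\,(A_0y)^{2g}}{\Gamma((5g-1)/2)} .$$
As $y\to\infty$, with $n=(4/5)^5y^4$,
\begin{equation}\label{Fasym}
{\cal F}(y)\sim\frac58\sqrt{\frac6{5\pi^3}}\,\sqrt{8\pi n}\;e^{n/4}.
\end{equation}
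\end{lmm}

\proof By (\ref{height}), (\ref{expmom}) and (\ref{zeta}), we have
$T_m(\ell)\sim b_mz^m\E e^{Y/z}$, and it is enough to find the
asymptotics of each moment of $Y$. The formal series
$F(x,\lambda)=\sum_mb_mx^m\E e^{\lambda Y}$ satisfies
$$F(x,\lambda)=x+\sum_kq_k\sum_{k\mbox{\scriptsize-paths}}\
\prod_{\mbox{\scriptsize offsets }j}F(xe^{\lambda j/2},\lambda).$$
By symmetry, $F=\sum_gF_g(x)\lambda^{2g}$, with $F_0=r$. Extracting
$\lambda^{2g}$ shows inductively that $F_g$ is a polynomial in $r$
divided by a power of $1-\varphi'(r)$.

We claim that $F_g=O(\delta^{(1-5g)/2})$ for $g\geq1$. Consider a term
of the equation at order $\lambda^{2g}$, with $i$ factors other than
an undifferentiated $F_0$, and $p$ derivatives in total. The number
$p$ is even, and by induction the term is
$O(\delta^{-5g/2+i/2+p/4})$. The terms $(i,p)=(1,0)$ add up to
$\varphi'(r)F_g$. Of the others, only $(2,0)$ and $(1,2)$ can reach
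the order $\delta^{1-5g/2}$, so
$$(1-\varphi'(r))F_g=\Phi\sum_{0<h<g}F_hF_{g-h}
+\frac{\varsigma x_c^2}8F_{g-1}''+O(\delta^{(3-5g)/2}).$$
As $1-\varphi'(r)\sim2\sqrt{\Phi x_c\delta}$, this proves the claim.
It also shows that the leading coefficients obey a rescaled version of
the recursion for $u_g$. Explicitly, since
$(A_0/a)^2=3\varsigma/(4\sqrt{\Phi x_c})$,
$$F_g\sim-\sqrt{x_c/\Phi}\;u_g\,(A_0/a)^{2g}\,\delta^{(1-5g)/2}.$$
For $g=0$ the same holds with $r-r_c$ in place of $F_0$. The dominant
singularities of the algebraic function $F_g$ are the $d$ points where
$x^d=x_c^d$, and they contribute equally when $m\equiv1\pmod d$. The
transfer theorem \cite[Chapter VI]{FS} yields the first statement.

By (\ref{stokes}) and Stirling's formula, the term of index $g=\nu/2$
in ${\cal F}(y)$ is equivalent, as $\nu\to\infty$, to
$$\frac54\sqrt{\frac6{5\pi^3}}\,
\exp\Big(\nu\log y-\frac\nu4\log\nu+\frac\nu4-\frac{5\nu}4\log\frac54\Big).$$
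The exponent is concave in $\nu$. Its maximum is $n/4$, attained at
$\nu=n$, where the second derivative is $-1/(4n)$. Summing over even
$\nu$ gives (\ref{Fasym}). \cq

\section{Large trees}\label{s:large}

Leaf factors may be negative in a large tree. We let $T_m^*(\ell)$ and
$U_m^*(N)$ be the sums restricted to trees all of whose labels satisfy
$z\geq N/4$. The restriction is removed in Section \ref{s:complex}.

\subsection{The linear equation}

Suppose that one child of the root has offset $j$, and that the
subtrees at all other children have size at most $M$. The generating
function of the root together with these other subtrees is
$$\KK_t(\ell,j)=\sum_kq_k\sum\ \prod_{j'}S_{\ell+j'}(t).$$
Here the inner sum is over $k$-paths with a marked down-step of offset
$j$, and $j'$ runs over the other offsets. This is a polynomial in $t$
of degree at most $JM$, with nonnegative coefficients, and only powers
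of $t^d$ appear. It acts on functions of $\ell$, and on functions of
$(m,\ell)$, by
$$\KK_t\psi(\ell)=\sum_j\KK_t(\ell,j)\psi(\ell+j),\qquad
(\KK f)_m(\ell)=\sum_{j,n}[t^n]\KK_t(\ell,j)\,f_{m-n}(\ell+j).$$

We now build approximate fixed points of $\KK_t$. Let $t_0>0$ be a
small constant, to be chosen in Section \ref{s:laplace}, and let
$t\geq t_0/N$. Then $x=tz$ is bounded away from $0$. Fix a smooth
$\chi:\mathbb{R}\to[0,1]$ that vanishes on $(-\infty,1]$ and equals $1$
on $[2,\infty)$, and set
$$\psi_t(\ell)=\chi(M\delta)\,\mu(x)\,e^{-A(x)/t}\big(1+(-1)^\ell t\eta(x)\big),
\qquad \mu=\sqrt{r/H_\kappa},$$
with $\psi_t(\ell)=0$ if $x\geq x_c$. The function $\eta$ is analytic
in $\kappa$, and is specified in the next proof.

\begin{lmm}\label{wkb}
There are constants $L,D$ such that, for large $N$, the functions
$\psi_t^\pm=(1\mp Lt/A(x))\psi_t$ have the following properties.

\noindent{\rm (i)} If $\delta\geq D/M$, then
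$\psi_t/2\leq\psi^\pm_t\leq2\psi_t$ and
$\pm(\psi_t^\pm-\KK_t\psi_t^\pm)\geq N^{-2}\delta^{-2}\psi_t$ at $\ell$.

\noindent{\rm (ii)} If $\delta<D/M$, then
$\psi_t^\pm-\KK_t\psi_t^\pm=O(M^{-3/8})$ at $\ell$. This difference
vanishes if $\delta<1/(2M)$.
\end{lmm}

\proof We may assume that $\delta\geq1/(2M)$, and then $t\asymp1/N$. A
unit change of label changes $x$ by $t/2$, which is $o(\delta)$. Lemma
\ref{bush}, Lemma \ref{paths}(ii) and (\ref{deriv}) give
\begin{equation}\label{kern}
\KK_t(\ell,j)=K_j+\frac{tj}4\,r'(x)\Big(\partial_rK_j-\frac{K_j}r\Big)
+(-1)^\ell t\rho_j+O(t^2\delta^{-2}),
\end{equation}
where the $\rho_j$ are analytic in $r$. For
$\phi(x)=\mu(x)e^{-A(x)/t}$, Taylor's formula and (\ref{deriv}) give
$$\frac{\phi(x+jt/2)}{\phi(x)}
=e^{j\kappa}\Big(1+\frac t2\Big(j\frac{\mu'}\mu+\frac{j^2\kappa'}2\Big)
+O(t^2\delta^{-2})\Big).$$
Suppose that $\delta\geq3/M$, so that $\chi$ plays no role, and expand
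$\KK_t\psi_t/\psi_t$. The term of order zero is $H(r,\kappa)=1$. The
first-order term that does not involve $(-1)^\ell$ is
$$\frac t2\Big(H_\kappa\frac{\mu'}\mu+\frac{H_{\kappa\kappa}\kappa'}2
+\frac{r'}2\Big(H_{r\kappa}-\frac{H_\kappa}r\Big)\Big)
=\frac{tH_\kappa}2\,\frac{\d}{\d x}\log\Big(\mu\sqrt{H_\kappa/r}\Big)=0 .$$
The other first-order term is
$(-1)^\ell t\big(\sum_j\rho_je^{j\kappa}-\eta\,(1-H(r,\kappa+\ii\pi))\big)$.
Since $H(r,\kappa+\ii\pi)<H(r,\kappa)=1$, also at $\kappa=0$, we can
choose $\eta$ so as to cancel it. Thus
\begin{equation}\label{resid}
\KK_t\psi_t=\big(1+O(t^2\delta^{-2})\big)\psi_t .
\end{equation}

Next let $f=t/A(x)$, which is of order $(M\delta)^{-5/4}$. We have
$\KK_t(\ell,j)\psi_t(\ell+j)/\psi_t(\ell)=K_je^{j\kappa}+O(t/\delta)$.
Combining this with (\ref{resid}) and (\ref{deriv}),
$$\frac{\KK_t(f\psi_t)-f\psi_t}{\psi_t}
=\frac t2H_\kappa f'+O(ft^2\delta^{-2})
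=\frac{t^2\kappa H_\kappa}{A^2}+O(ft^2\delta^{-2}).$$
The main term is of order $t^2\delta^{-2}$, and it dominates when
$M\delta$ is large. Taking $L$ large and then $D$ large proves (i).

In the range of (ii), $\psi_t^\pm$ equals $M^{1/8}(1+O(1/N))$ times a
function of $M\delta$ that is bounded together with its first two
derivatives. A unit change of label changes $M\delta$ by
$O(M/N)=O(M^{-1/4})$. By (\ref{kern}),
$\KK_t(\ell,j)=K_j(r_c)+O(M^{-1/2})$, and $(K_j(r_c))_j$ is a symmetric
probability distribution. A second-order Taylor expansion gives the
bound $O(M^{1/8-1/2})$. \cq

\subsection{Integrating over $t$}\label{s:laplace}

Define
$$\omega_m(\ell)=\int_{t_0/N}^\infty t^{1/2-m}\,\psi_t(\ell)\,\frac{\d t}t,$$
and define $\omega^\pm$ in the same way from $\psi^\pm$. The point of
this definition is that applying $\KK$ to such an integral amounts
exactly to applying $\KK_t$ to the integrand.

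The function
$$\vartheta(x)=-x\frac{\d}{\d x}\frac{A(x)}x=\frac{A(x)}x+2\kappa(x)$$
decreases from $\infty$ to $0$. Away from $x=0$ it satisfies
$\vartheta\asymp\delta^{1/4}$ and $|\vartheta'|\asymp\delta^{-3/4}$. So
$-m\log t-A(tz)/t$ is strictly concave in $\log t$. It attains its
maximum $\Lambda_m(z)$ at $t_m=x_m/z$, where $\vartheta(x_m)=m/z$. We
fix $t_0$ so small that $t_m\geq2t_0/N$ for all the sizes and labels
that we consider. Write
$\Lambda_m(z)=m\log(z/x_c)+\Gamma_m(z)$, and let $\delta_m$ be the
value of $\delta$ at $x_m$. Treating $m$ as a real variable, we have
$\Gamma_0=0$ and $\partial_m\Gamma_m=\log(x_c/x_m)$. Therefore
\begin{equation}\label{Gam}
\delta_m\asymp\frac{m^4}{N^4}=\frac{G^{4/5}}M,\qquad
\partial_m^2\Gamma_m\asymp\frac{m^3}{N^4},\qquad
\Gamma_m\asymp G,\qquad \partial_z\Lambda_m=2\kappa(x_m)=O(1).
\end{equation}
For all $m\geq1$ we introduce the envelope
$$\Omega_m(z)=m^{-3/2}(1+G)^{1/2}e^{\Lambda_m(z)} .$$

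\begin{lmm}\label{laplace}
Uniformly as $G\to\infty$,
\begin{equation}\label{omega}
\omega^\pm_m(\ell)\sim\omega_m(\ell)\sim t_m^{1/2}\mu(x_m)
\sqrt{\frac{2\pi}{z\,x_m|\vartheta'(x_m)|}}\;e^{\Lambda_m(z)}\asymp\Omega_m(z).
\end{equation}
For large $G$ we also have
\begin{equation}\label{gain}
\pm(\omega^\pm-\KK\omega^\pm)_m(\ell)\geq c\,M^{-1/2}G^{-8/5}\,\Omega_m(z).
\end{equation}
\end{lmm}

\proof We apply Laplace's method in the variable $\delta/\delta_m$.
Near the maximum, the second and third derivatives of the exponent are
$O(G)$, and the second is of exact order $G$. By concavity, the region
where $\delta/\delta_m$ is not close to $1$ is damped by a factor
$e^{-cG}$. The other factors of the integrand are bounded by powers of
$\delta/\delta_m$, which lies between $cG^{-4/5}$ and a bounded
multiple of $1/\delta_m$, and for large $\delta/\delta_m$ concavity
gives an exponential decay in $G\delta/\delta_m$. At the maximum,
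$t/A\asymp1/G$. This proves the equivalences in (\ref{omega}). The
order of magnitude follows from (\ref{Gam}) and $\mu\asymp\delta^{-1/8}$.

Now integrate the bounds of Lemma \ref{wkb}. The range
$\delta\geq D/M$ contributes at least a constant times
$N^{-2}\delta_m^{-2}\Omega_m\asymp M^{-1/2}G^{-8/5}\Omega_m$. The
remaining range contributes in absolute value at most
$$CM^{-3/8}N^{-1/2}M^{-1}(z/x_c)^me^{Cm/M}\leq CM^{-1/2}e^{-cG}\,\Omega_m ,$$
which is negligible in comparison. \cq

We can now match $\omega$ with Lemma \ref{window}. Let $N\to\infty$
with $m/M$ bounded, and let $n=(4/5)^5m^5/(az)^4$. Then (\ref{crit})
gives $\kappa(x_m)\sim m/2z$, $m\delta_m\sim5n/4$,
$\Gamma_m=n/4+o(1)$ and $zx_m|\vartheta'(x_m)|\sim m/4\delta_m$. Since
$\mu^2\sim r_c/(\varsigma\kappa)=3/(2\Phi\kappa)$, the explicit
expression in (\ref{omega}) is equivalent to
$$\sqrt{\frac{15\,x_c}{4\Phi}}\;m^{-3/2}\Big(\frac z{x_c}\Big)^m\sqrt{8\pi n}\;e^{n/4}.$$
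Compare this with (\ref{Fasym}), and set
$$C_0=d\cdot\frac58\sqrt{\frac6{5\pi^3}}\sqrt{\frac4{15}}=\frac d{\sqrt{8\pi^3}} .$$
We obtain the following. Given $\eps>0$, for every large $X$ and every
$N\geq N_0(X)$,
\begin{equation}\label{start}
\begin{array}{ll}
(1-\eps)C_0\,\omega_m^-(\ell)\leq T_m(\ell)\leq(1+\eps)C_0\,\omega_m^+(\ell)
&\mbox{ for }(X-J)M\leq m\leq XM,\\[1mm]
T_m(\ell)\leq C_1\,\Omega_m(z)&\mbox{ for }m\leq XM,
\end{array}
\end{equation}
where $m\equiv1\pmod d$, and where $C_1$ does not depend on $X$.

\subsection{Comparison}

The next lemma bounds the nonlinear part of the recursion.

\begin{lmm}\label{nonlin}
Let $2\leq k\leq J+1$, $G\geq1$ and $|z_i-z|\leq J$. The sum of
$\prod_{i=1}^k\Omega_{m_i}(z_i)$ over all $m_1+\cdots+m_k=m$ such that
at least two of the $m_i$ exceed $M$ is at most
$CM^{-1/2}\exp(-cG^{4/5})\,\Omega_m(z)$.
\end{lmm}

\proof By (\ref{Gam}) we can replace each $z_i$ by $z$. Assume that
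$m_1$ is the largest size and that $m_2>M$, and let $n=m-m_1$. As
$\Gamma$ is convex and vanishes at $0$, we have
$\sum_{i\geq2}\Gamma_{m_i}\leq\Gamma_n$. Since $m_1\geq m/k$,
$$\Gamma_m-\Gamma_{m_1}-\Gamma_n
=\int_0^{m_1}\!\!\int_0^n(\partial_m^2\Gamma)_{s+s'}\,\d s'\,\d s
\geq c\,n\,\delta_m\geq c\,G^{4/5}.$$
So the product is at most
$C(1+G)^{k/2}\exp(-cG^{4/5})\,\Omega_m\prod_{i\geq2}m_i^{-3/2}$.
Summing over $m_2>M$ and over $m_3,\ldots,m_k$ gives the result. \cq

\begin{prp}\label{sharp}
Uniformly as $G\to\infty$, with $m\leq\Theta N$ and $m\equiv2\pmod d$,
\begin{equation}\label{Ustar}
U_m^*(N)\sim C_0\,P(x)\,t^{1/2}\sqrt{\frac{2\pi}{Nx|\vartheta'(x)|}}\;e^{\Lambda_m(N)}
\asymp\Omega_m(N),
\end{equation}
where $\vartheta(x)=m/N$ and $t=x/N$.
\end{prp}

\proof Fix $\eps\in(0,1)$, then a large $X$, then a large $N$. In the
first two steps, $m\equiv1\pmod d$, $m\geq(X-J)M$ and
$z\leq2N+J(\Theta N-m)$. The last condition is inherited by the
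subtrees of a tree.

{\em Upper bound.} We show by induction on $m$ that
$T^*_m\leq(1+\eps)C_0\,\omega_m^+$. For $m\leq XM$ this follows from
(\ref{start}), since all leaf factors are then positive. It is also
clear if $z<N/4$, where $T_m^*=0$. Let $m>XM$ and $z\geq N/4$. The
induction hypothesis, (\ref{omega}) and (\ref{start}) show that
$T^*_{m'}\leq C_2\Omega_{m'}$ for all $m'<m$, with $C_2$ independent of
$X$. Decompose a tree at its root. Either exactly one subtree has size
larger than $M$, and then this size is at least $m-JM$, or at least two
subtrees do. By Lemma \ref{nonlin},
$$T_m^*\leq(\KK T^*)_m+CM^{-1/2}e^{-cG^{4/5}}\Omega_m
\leq(1+\eps)C_0(\KK\omega^+)_m+CM^{-1/2}e^{-cG^{4/5}}\Omega_m .$$
As $G\geq X^5$ and $X$ is large, (\ref{gain}) closes the induction.

{\em Lower bound.} We modify $\omega^-$ to take the restriction on
labels into account. For a small constant $\lambda>0$, let
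$h(\ell)=1-e^{-\lambda(z-N/2)}$ and
$$\widehat\omega_m(\ell)=\int_{t_0/N}^{x_c/(0.9N)}
t^{1/2-m}\,h(\ell)\,\psi_t^-(\ell)\,\frac{\d t}t .$$
We claim that $\KK\widehat\omega\geq\widehat\omega$ when $z\geq N/2$
and $m>XM$. Indeed,
$$\KK_t(h\psi_t^-)-h\psi_t^-=h\,(\KK_t\psi_t^--\psi_t^-)
+e^{-\lambda(z-N/2)}\sum_j\KK_t(\ell,j)\psi_t^-(\ell+j)(1-e^{-\lambda j/2}).$$
If $z\leq0.8N$, then $\delta\geq1/9$ on the whole range of
integration. The last sum is then
$\psi_t^-(\ell)(1-H(r,\kappa-\lambda/2)+o(1))$, which is positive for
small $\lambda$, and the first term is nonnegative by Lemma
\ref{wkb}(i). If $z\geq0.8N$, then $h=1-O(e^{-cN})$ and the second term
is negligible, so the bounds of Lemma \ref{wkb} hold for $h\psi^-_t$
up to a factor $2$. Now either the range of integration avoids
$\{\delta<D/M\}$, and the integrand is nonnegative, or it contains all
$t\geq t_0/N$ with $\delta\geq D/M$, and the proof of (\ref{gain})
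applies. This proves the claim.

We deduce by induction that $T_m^*\geq(1-\eps)C_0\,\widehat\omega_m$.
For $z<N/2$ the right-hand side is nonpositive. For $z\geq N/2$, trees
of size $O(M)$ are not affected by the restriction on labels. So the
inequality follows from (\ref{start}) and (\ref{omega}) if $m\leq XM$,
and from $T^*_m\geq(\KK T^*)_m$ if $m>XM$. Finally, if $z=N+O(1)$ then
$\widehat\omega_m\sim\omega_m$.

{\em Conclusion.} Since $\eps$ is arbitrary, we have shown that
$T_m^*(\ell)\sim C_0\,\omega_m(\ell)$ for $\ell\in\{0,-1\}$ as
$G\to\infty$. Now let $m\equiv2\pmod d$. By Lemma \ref{nonlin}, pairs
of trees that both have size larger than $M$ contribute $o(\Omega_m)$
to $U_m^*$. The other pairs contribute
$$(1+o(1))\,C_0\int_{t_0/N}^\infty t^{1/2-m}
\big(S_0(t)\psi_t(-1)+S_{-1}(t)\psi_t(0)\big)\frac{\d t}t .$$
The two labels have $z=N\pm1/4$. Near the maximum of the exponent, the
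bracket is therefore equivalent to
$2\cosh(\kappa/2)\,r\mu\,e^{-A/t}=Pe^{-A/t}$, evaluated at $x=tN$. We
conclude as in Lemma \ref{laplace}. \cq

\section{Complex vertex weights}\label{s:complex}

In this section $m\equiv2\pmod d$, $m\leq\Theta N$ and $G$ is large.
By a {\em pair} we mean a pair of labeled trees with root labels $0$
and $-1$ and total size $m$. The total weight of all pairs is
$[x^m]r^2\leq Cx_c^{-m}m^{-3/2}$. So (\ref{Gam}) and (\ref{Ustar}) give
\begin{equation}\label{planar}
N^m[x^m]r^2\leq Ce^{-cG}\,U_m^*(N).
\end{equation}

\subsection{Low labels}

Let $s(\ell)=N+\ell/2$ for $\ell\geq0$, and
$s(\ell)=\sqrt{N^2+\ell^2/4}$ for $\ell<0$. For $|\alpha|\leq\pi/2$ we
have $|Ne^{\ii\alpha}+\lceil\ell/2\rceil|\leq s(\ell)+1$. Since
$m\leq\Theta N$, the product of these moduli over the leaves of a pair
is at most $C\prod_vs(\ell_v)$.

\begin{lmm}\label{low}
Fix $\theta_0,\beta>0$ and assume that $m\geq\theta_0N$. Give each leaf
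the factor $s(\ell_v)$. Then the pairs having a label
$\ell\leq-2\beta N$ have total weight at most $e^{-cN}U_m^*(N)$ for
large $N$, where $c>0$ depends also on $\theta_0$ and $\beta$.
\end{lmm}

\proof All labels are $O(N)$. Let $\bar s$ be the maximum of $s$ over
the nodes of a pair. By (\ref{planar}), there is $\beta'>0$ such that
pairs with $\bar s\leq(1+\beta')N$ satisfy the stated bound. Decreasing
$\beta$, we may assume that $s\leq(1+\beta'/2)N$ on $[-2\beta N,0]$. As
there are only polynomially many choices, we can fix
$\bar s\geq(1+\beta')N$, a label $\ell_1$ of the pair with
$s(\ell_1)=\bar s$, and a label $\ell_2\leq-2\beta N$ of the pair.

Let $\eps>0$ be small, and set
$$t=\frac{x_c-2\eps}{\bar s},\qquad
\bar x(\ell)=t\min(s(\ell),\bar s)+\eps,\qquad
\bar\kappa(\ell)=\kappa(\bar x(\ell)+\eps/2).$$
We count trees on which $s\leq\bar s$, with an extra factor $t$ per
leaf. The function $\bar x$ is $O(1/N)$-Lipschitz and at most
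$x_c-\eps$. Since $r=x+\varphi(r)$, an induction on the height shows
that, for large $N$, the trees with root label $\ell$ have total
weight at most $r(\bar x(\ell))$.

Let ${\cal G}(\ell,\ell')$ be the total weight of such trees with a
marked node of label $\ell'$, whose subtree is removed. A step of
offset $j$ from label $\ell$ towards the mark has weight at most
$(1+o(1))K_j(r(\bar x(\ell)))$. Let $e(\ell)$ be the exponential of
minus the sum of $\bar\kappa$ over the labels between $\ell$ and
$\ell'$. Then $e(\ell+j)\leq(1+o(1))e^{\pm j\bar\kappa(\ell)}e(\ell)$,
with a sign that depends only on the side of $\ell'$ on which $\ell$
lies. Moreover $H(r(\bar x),\bar\kappa)\leq1-c_\eps$. Summing over the
depth of the mark gives ${\cal G}(\ell,\ell')\leq C_\eps e(\ell)$.

Now mark nodes with labels $\ell_1$ and $\ell_2$, and sum over the
label at which their ancestral lines separate. The pairs under
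consideration have total weight at most
$$C_\eps N\,t^{-m}\exp\Big(-\sum_{\ell\in I}\bar\kappa(\ell)\Big),$$
where $I$ is the smallest interval containing $0$, $\ell_1$ and
$\ell_2$. If $\ell_1>0$, the labels in $[0,\ell_1]$ contribute
$A(tN)/t-O(\eps N)$ to the sum. Those in $[-2\beta N,0]$ contribute at
least $cN$, because $\bar x$ is bounded away from $x_c$ there. If
$\ell_1<0$, the slope of $s$ on $[\ell_1,0]$ is at most $(1-c)/2$ in
absolute value. The sum is then at least $(1+c)A(tN)/t-O(\eps N)$, and
$A(tN)/t\geq cN$. In both cases $c$ does not depend on $\eps$, and we
obtain the bound $C_\eps N\exp(\Lambda_m(N)-cN+O(\eps N))$. We conclude
by (\ref{Ustar}), taking $\eps$ small. \cq

\subsection{A Fourier bound}

\begin{prp}\label{fourier}
As $G\to\infty$ we have $U_m(N)\sim U_m^*(N)$. For large $G$ and
$|\alpha|\leq\pi/2$,
$$|U_m(Ne^{\ii\alpha})|\leq Ce^{-c\alpha^2G}\,U_m(N).$$
\end{prp}

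\proof Let $\theta_0$ be a small constant. If $m\leq\theta_0N$, all
labels satisfy $|\ell|\leq N/2$, so $U_m=U_m^*$. Otherwise the first
claim follows from Lemma \ref{low}.

For a leaf $v$, let now $\zeta_v=\lceil\ell_v/2\rceil/N$. If
$\zeta>-1$, then
$$|e^{\ii\alpha}+\zeta|^2=(1+\zeta)^2-2\zeta(1-\cos\alpha)
\leq(1+\zeta)^2\exp\Big(-\frac{2(1-\cos\alpha)\zeta}{(1+\zeta)^2}\Big).$$
So the modulus of the contribution of a pair to $U_m(Ne^{\ii\alpha})$
is at most its contribution to $U_m(N)$ times $e^{-(1-\cos\alpha)Z}$,
where $Z=\sum_v\zeta_v/(1+\zeta_v)^2$. This holds as soon as all
$\zeta_v>-1$.

Suppose that $m\leq\theta_0N$. Let $\E_N$ be the expectation for a
pair chosen proportionally to its contribution to $U_m(N)$. By
Jensen's inequality,
$$|U_m(Ne^{\ii\alpha})|/U_m(N)\leq\E_Ne^{-(1-\cos\alpha)Z}
\leq\big(\E_Ne^{-Z}\big)^{1-\cos\alpha}.$$
We have $e^{-Z}\prod(1+\zeta_v)\leq\exp(C\sum\zeta_v^2)$. Also
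$\sum\zeta_v^2\leq C\theta_0^2({\cal H}+1)^2/m$, where ${\cal H}$ is the
larger of the two heights. If $\theta_0$ is small enough,
(\ref{height}) and (\ref{planar}) give $\E_Ne^{-Z}\leq Ce^{-cG}$, as
wanted.

Suppose now that $m\geq\theta_0N$, so that $G\asymp N$. By Lemma
\ref{low}, we can discard the pairs with a label $\leq-2\beta N$, at a
cost $e^{-cN}U_m(N)$. By (\ref{planar}), we can also discard the
remaining pairs with $\sum\max(\zeta_v,0)\leq c_1N$, provided $c_1$ and
$\beta$ are small; here $c_1$ can be fixed before $\beta$. The
$\zeta_v$ are bounded, so all other pairs satisfy
$Z\geq cc_1N-C\beta N$. This is at least a constant times $N$ for
small $\beta$, and the result follows. \cq

\section{Proofs of the main results}\label{s:proofs}

\subsection{Proof of Theorem \ref{main}}

Given $m$ and $N$, let $\bV$ be the random integer defined by
$$\PP(\bV=m-2g)=\widetilde B_{g,m-2g}\,N^{m-2g}/U_m(N).$$
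This is a probability distribution by Proposition \ref{formula}, and
$\E e^{s\bV}=U_m(Ne^s)/U_m(N)$ for complex $s$. Let
$\vartheta(x)=m/N$. Differentiating this relation and the definition
of $\Lambda_m$, we find
\begin{equation}\label{var}
N\partial_N\Lambda_m(N)=2N\kappa(x),\qquad
\sigma^2:=(N\partial_N)^2\Lambda_m(N)=\frac{N\,(A(x)/x)^2\,\varpi(x)}{x|\vartheta'(x)|}.
\end{equation}
The parameter $\kappa$ is an analytic function of $m/N\in[0,\Theta]$.
So $\Gamma_m(N)/m$ is an analytic function of $m/N$, and it vanishes
to order $4$ at $0$. The second and third derivatives of $\Lambda_m$
in $\log N$ are therefore $O(G)$. The prefactor in (\ref{Ustar}) is
multiplied by $1+o(1)$ when $N$ is. By Propositions \ref{sharp} and
\ref{fourier}, for every real $s$, as $G\to\infty$,
$$\E\exp\Big(s\,\frac{\bV-2N\kappa(x)}{\sqrt G}\Big)
=\exp\Big(\frac{s^2\sigma^2}{2G}\Big)+o(1).$$
Along any sequence for which $\sigma^2/G$ converges,
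$(\bV-2N\kappa)/\sqrt G$ thus converges in law to a centered Gaussian
variable. By Proposition \ref{fourier}, its characteristic function is
bounded by $Ce^{-cs^2}$ for $|s|\leq\pi\sqrt G/2$. This has two
consequences.

First, $\sigma^2\geq cG$ for large $G$. Applying this with $m/N$
fixed, we see from (\ref{var}) that $\varpi>0$ on $(0,x_c)$. Hence
$2x\kappa/A=-x(\log A)'$ is increasing. It tends to $0$ at $0$ and to
$\infty$ at $x_c$, which gives the existence and uniqueness of $x$ in
the theorem.

Second, since $\bV\equiv m\pmod 2$, Fourier inversion on
$[-\pi/2,\pi/2]$ and dominated convergence give
\begin{equation}\label{llt}
\PP(\bV=V)\sim\frac2{\sqrt{2\pi\sigma^2}}
\qquad\mbox{whenever }V=2N\kappa(x)\equiv m\!\!\pmod2 .
\end{equation}

Now let $g,V,x$ be as in the theorem. Put $m=V+2g$ and
$N=V/2\kappa(x)$. Then $NA(x)/x=2g$, so that $\vartheta(x)=m/N$,
$t=x/N=A(x)/2g$ and $e^{\Lambda_m(N)}=t^{-m}e^{-2g}$. The condition
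$V\geq\eps g$ keeps $x$ away from $0$, so $m\leq\Theta N$ for some
$\Theta=\Theta(\eps)$. Moreover $G\asymp N\delta^{5/4}\asymp g$.
Inserting (\ref{Ustar}), (\ref{var}) and (\ref{llt}) in
$\widetilde B_{g,V}=N^{-V}U_m(N)\PP(\bV=V)$, we obtain
\begin{equation}\label{Btilde}
\widetilde B_{g,V}\sim\frac{d\,P(x)}{\sqrt{2\pi^3\varpi(x)}}\;
(2g)^{2g-3/2}\,e^{-2g}\,A(x)^{1/2-2g}\,x^{-V}.
\end{equation}

It remains to remove the factor $E+1$. Choose a map with probability
proportional to its contribution to $\widetilde B_{g,V}$, and let $F$
be its number of faces. Then $E=m-2+F\in[m-2,2m]$, and
$B_{g,V}=\widetilde B_{g,V}\,\E[1/(E+1)]$. We may assume that
$g/V\to\gamma\in[0,1/\eps]$. Set
$$\Psi_\gamma(\lambda)=\inf_y\big(-\log y-2\gamma\log A_\lambda(y)\big).$$
For $\gamma>0$ the infimum is attained at a unique nondegenerate
critical point, because $\varpi>0$. For $\gamma=0$ it equals
$-\log x_c$, computed for the weights $\lambda\bq$. So $\Psi_\gamma$ is
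differentiable in $\lambda$, and it is continuous in $\gamma\geq0$. By
(\ref{Btilde}) applied to $\lambda\bq$,
$$V^{-1}\log\E\lambda^F\longrightarrow\Psi_\gamma(\lambda)-\Psi_\gamma(1).$$
Chernoff's bound then shows that $F/V\to\Psi_\gamma'(1)$ in
probability. Each $\Psi_\gamma$ is convex in $\log\lambda$, as a limit
of such functions, so $\Psi'_{g/V}(1)\to\Psi'_\gamma(1)$. Finally
$m+V\Psi'_{g/V}(1)=2g\,\sE(x)$. Therefore
$\E[1/(E+1)]\sim1/(2g\,\sE(x))$, and the theorem follows. \cq

\subsection{Proof of Theorem \ref{order}}

For $V\geq\eps g$, the exponential factor in Theorem \ref{main} is
$\inf_yy^{-V}A(y)^{-2g}$. The other factors that depend on $V$ are
bounded, and are continuous functions of $V/g$. After multiplication
by $x^V$, the logarithm of the exponential factor is a concave
function of $V$. Its maximum $-2g\log A(x)$ is attained at
$V=4gx\kappa(x)/A(x)$, where the second derivative is
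$-1/(2g\varpi(x))$. For small $\eps$, the sum over the admissible
$V\geq\eps g$ is thus equivalent to $\sqrt{4\pi g\varpi(x)}/d$ times
the largest term. This is the announced expression, by Stirling's
formula.

For $V<\eps g$, take $m=V+2g$ and $N=\eps g$. Then $m/N\geq2/\eps$, so
the solution of $\vartheta(y)=m/N$ is at most some $y_\eps$, which
tends to $0$ with $\eps$. Hence
$e^{\Lambda_m(N)}\leq\sup_tt^{-m}e^{-A(y_\eps)/t}=(m/eA(y_\eps))^m$, and
$$B_{g,V}\,x^V\leq(x/N)^VU_m(N)\leq
C_\eps\,e^{Cg\eps\log(1/\eps)}\Big(\frac{2g}{eA(y_\eps)}\Big)^{2g},$$
where $C$ does not depend on $\eps$. Since $A(0+)>A(x)$, these terms
are exponentially negligible when $\eps$ is small. \cq

\subsection{Proof of Corollary \ref{quad}}

Here $d=1$, $x=r-3r^2$ and $H=r(4+2\cosh\kappa)$. So
$P=r\sqrt{\coth(\kappa/2)}$, and
$x=(1+2\cosh\kappa)/(4+2\cosh\kappa)^2$ is the $\kappa$-derivative of
$r\sinh(\kappa)/2$. Integrating by parts gives
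$A=r\sinh\kappa-2x\kappa$. The equation for $x$ becomes
$2x\kappa/(r\sinh\kappa)=V/(n+2)$, which is the one in the statement.
As $E=2n$, the first formula is (\ref{Btilde}).

For the second, note that $r=(1-\sqrt\delta)/6$. This gives
$$\kappa=\sqrt6\,\delta^{1/4}\Big(1+\frac{\sqrt\delta}4+O(\delta)\Big),\qquad
A=\frac{2\sqrt6}{15}\,\delta^{5/4}\Big(1+\frac5{28}\sqrt\delta+O(\delta)\Big).$$
The saddle point is $\delta=(5g/2n)(1+O(\sqrt{g/n}))$, and the factor
$1+5\sqrt\delta/28$ changes the minimum of $-V\log x-2g\log A$ by
$-(5g/14)\sqrt{5g/2n}+O(g^2/n)$. So if $g\to\infty$ with
$g=o(\sqrt n)$, then (\ref{third}) holds with $t_g$ replaced by an
explicit sequence $\tau_g$ that does not depend on $n$. Letting $g$
grow slowly enough for (\ref{BCf}) to hold shows that
$\tau_g\sim t_g$. For bounded $g$, (\ref{third}) is (\ref{BCf}). \cq

\end{document}
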